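\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ball}{\mathsf{Ball}}
\newcommand{\conn}{\mathsf{conn}}
\newcommand{\open}{\mathsf{open}}
\newcommand{\price}{\mathsf{price}}
\newcommand{\toll}{\mathsf{toll}}
\newcommand{\halo}{\mathsf{halo}}
\newcommand{\lvl}{\mathsf{level}}
\newcommand{\CkM}{\textsc{Constrained $k$-Median}}

\title{Approximation schemes for constrained clustering problems\\ in planar graphs and in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

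\begin{abstract}
In \CkM{}, every client has one of $\ell$ colors, and every facility charges an arbitrary, possibly infinite, fee that depends on how many clients of each color it serves. The goal is to assign the clients to at most $k$ facilities so that the sum of fees and distances is smallest. The problem covers non-uniform hard capacities, opening costs, lower bounds on cluster sizes, and fairness constraints, in any combination. We prove two results, neither of which violates any constraint:
\begin{itemize}
\item \emph{Approximation scheme for planar graphs}: in edge-weighted planar graphs, a $(1+\eps)$-approximate solution can be found in randomized time $n^{\Oh(\ell/\eps)}$.
\item \emph{Efficient approximation scheme for the plane}: in the Euclidean plane, a $(1+\eps)$-approximate solution can be found in deterministic time $f(\eps,\ell)\cdot n^{\Oh(\ell)}$.
\end{itemize}
In particular, \textsc{Capacitated $k$-Median} with arbitrary hard capacities has an EPTAS in the plane, and exactly fair $k$-median with a fixed number of groups has a PTAS in planar graphs.

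Both results come from compressing the traffic that crosses a separator. In planar graphs we construct balanced cuts on which $\Oh(1)$ bits per portal suffice. In the plane we show that at most scales $o(1)$ bits per portal suffice.
\end{abstract}

\section{Introduction}

The subject of this paper is clustering under constraints on the contents of the clusters. An instance of \CkM{} consists of a metric space, a set $C$ of \emph{clients}, a set $F$ of \emph{facilities}, and an integer $k$. Clients and facilities, together called \emph{terminals}, are placed at points of the space, and several may share a point. Each client has a color from $\{1,\dots,\ell\}$. Each facility $f$ comes with an arbitrary function
\[\open_f\colon\{0,\dots,|C|\}^\ell\to\mathbb{Q}_{\geq0}\cup\{\infty\},\]
which we can evaluate in polynomial time. A \emph{solution} is a map $\varphi\colon C\to F$ with $|\varphi(C)|\leq k$. The \emph{load} of $f$ is the vector $x_f$ that counts the clients of each color assigned to $f$. We minimize $\open(\varphi)+\conn(\varphi)$, where
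\[\open(\varphi)=\sum_{f\in F}\open_f(x_f)\qquad\text{and}\qquad\conn(\varphi)=\sum_{c\in C}\dist(c,\varphi(c)).\]
Infinite fees express hard constraints, such as capacities or the fairness conditions of~\cite{CKLV17,BCFN19}.

Without such constraints, approximation schemes are known both in the plane and in planar graphs. For the plane they go back to Arora, Raghavan, and Rao~\cite{ARR98}, and they now run in near-linear time~\cite{CFS21}. For planar graphs, Cohen-Addad, Klein, and Mathieu~\cite{CKM19} proved that local search is a PTAS for \textsc{$k$-Median}. Cohen-Addad, Pilipczuk, and Pilipczuk gave a PTAS for \textsc{Facility Location} with arbitrary opening costs~\cite{CPP19b}. In the paper that is our starting point~\cite{CPP19a}, they gave \emph{efficient} schemes (EPTASes, with running time $f(\eps)\cdot n^{\Oh(1)}$) for uniform opening costs and for \textsc{$k$-Median} with $(1+\eps)k$ facilities. These arguments use the freedom to send a client to any open facility.

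Constraints remove this freedom, and much less is known about them. In general metrics, most work on \textsc{Capacitated $k$-Median} allows the capacities or the budget $k$ to be exceeded; see~\cite{DL26}. For uniform capacities, Cohen-Addad~\cite{CA20} gave a PTAS in the plane and a quasi-polynomial scheme in doubling metrics. Wu, Feng, and Wang~\cite{WFW22} gave a quasi-polynomial scheme for fair $k$-median in doubling metrics. There are also schemes for broad families of constraints whose running time is exponential in $k$; see~\cite{BGI25}.

For planar graphs the closest work is on metric embeddings. Improving on~\cite{CLPP23,CCCLPP25}, Le~\cite{Le26} embedded planar metrics into graphs of treewidth $\Oh(\eps^{-1}\log n)$ with expected distortion $1+\eps$, where the dependence on $n$ is optimal. This yields a PTAS when the dynamic program needs $\Oh(1)$ bits per vertex of a bag. In constrained clustering it needs the \emph{number} of clients passing through each vertex, so the running time is $n^{\Oh(\ell\log n/\eps)}$. A similar bottleneck arises in Euclidean vehicle routing~\cite{Sit25}, for which a PTAS was found recently~\cite{FGMRS26}.

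\subparagraph*{Our results.}
Our tool for planar graphs is a separator theorem in which the portals form a chain. Let $c$ be a large absolute constant. A \emph{chained cut} of a graph $G$ consists of
\begin{itemize}
\item a partition $(A,B)$ of $V(G)$;
\item vertices $z_1,\dots,z_q$ and positive integers $t_1,\dots,t_q$ such that
\begin{equation}\label{eq:chain}
\dist(z_i,z_{i+1})\leq t_i\quad\text{and}\quad t_{i+1}\leq c\,t_i\qquad\text{for all }i<q;
\end{equation}
\item for all $x,y$ on different sides, an index $i=i(x,y)$ with $\dist(x,z_i)+\dist(z_i,y)\leq\dist(x,y)+2t_i$.
\end{itemize}
We put $\toll(x,y)=t_{i(x,y)}$ if $x$ and $y$ are on different sides, and $\toll(x,y)=0$ otherwise.

\begin{theorem}\label{thm:cut}
Let $G=(V,E)$ be a plane triangulation with unit edge lengths, let $L\geq c$ be an integer, and let $w\colon V\to\mathbb{Z}_{\geq0}$ be nonzero with $w(v)\leq w(V)/2$ for all $v$. In expected time $\poly(|V|,L)$ one can sample a chained cut with $q\leq cL$ and $w(A),w(B)\leq\frac34w(V)$ such that
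\[\E[\toll(x,y)]=\Oh\bigl(\dist(x,y)/L+L\bigr)\qquad\text{for all }x,y\in V.\]
\end{theorem}

The unit lengths and the additive term are harmless, because edges can be subdivided finely. Theorem~\ref{thm:cut} leads to our first scheme. Throughout, $n$ bounds the number of terminals and of vertices, and factors polynomial in the bit length of the input are omitted.

\begin{theorem}\label{thm:planar}
Given $\eps>0$ and an instance of \CkM{} in an edge-weighted planar graph, one can compute in randomized time $n^{\Oh(\ell/\eps)}$ a solution that is $(1+\eps)$-approximate with probability at least $1/2$.
\end{theorem}

In the Euclidean plane we remove $\eps$ from the exponent.

\begin{theorem}\label{thm:plane}
Given $\eps>0$ and an instance of \CkM{} in the Euclidean plane, one can compute a $(1+\eps)$-approximate solution in deterministic time $2^{\ell\cdot2^{\poly(1/\eps)}}\cdot n^{\Oh(\ell)}$.
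\end{theorem}

\begin{corollary}
Each of the following problems has a randomized PTAS in planar graphs and an EPTAS in the plane, with no constraint violated: \textsc{Capacitated $k$-Median} and \textsc{Capacitated Facility Location} with arbitrary hard capacities, their variants with lower bounds, and \textsc{Fair $k$-Median} with a fixed number of groups.
\end{corollary}
\begin{proof}
For the capacitated and lower-bounded problems take $\ell=1$ and $\open_f(0)=0$. For $x>0$, let $\open_f(x)$ be the opening cost of $f$ if $x$ lies between the lower bound and the capacity of $f$, and $\infty$ otherwise. For facility location take $k=|F|$. For fairness, color each client by the set of groups containing it, and let $\open_f(x)$ be $0$ if $x$ is zero or has the required proportions, and $\infty$ otherwise.
\end{proof}

We do not obtain an efficient scheme for all planar graphs, and our proofs do not apply to squared distances.

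\subparagraph*{Our techniques.}
Both algorithms split the instance recursively to depth $\Oh(\log n)$ and guess how the clients cross each separator. The relative error per level must be about $1/L$, where $L=\eps^{-1}\log n$. This calls for about $L$ portals, and the question is how many bits describe the traffic through them.

On a chained cut, $\Oh(L)$ bits are enough. We round the number of clients at $z_i$ down to a multiple of a unit proportional to $1/t_i$ and pass the remainder on to $z_{i+1}$. By~\eqref{eq:chain} this is cheap, and an average portal is left with $\Oh(1)$ units.

The proof of Theorem~\ref{thm:cut} shares three ingredients with Le's construction~\cite{Le26}: a minimax reduction to a fixed mass distribution, a local scale defined by balls of mass $1/L^2$ (compare also~\cite{MP03}), and the thickening of a separator in proportion to this scale. What is new is the chain. A sequence satisfying~\eqref{eq:chain} spends a portal on every scale through which it passes, even where there is no mass to pay for it. We show that, apart from parts that attach in a tree-like way, the graph splits into $\Oh(L^2)$ connected patches, each of diameter comparable to its local scale. This step uses a variant of the Voronoi spokes and diamonds of~\cite{MP15,PLW18,CPP19a}. An argument in the style of Lipton and Tarjan~\cite{LT79} then gives a connected separator that a chain of length $\Oh(L)$ can follow.

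For Theorem~\ref{thm:plane} we use a shifted quadtree~\cite{Aro98}, and we can afford only $\Oh(\eps L)$ bits. The traffic across a side of a square is a measure on an interval. Such a measure has a short description if it is concentrated on a small part of the interval, and also if it is nearly uniform on short blocks. We prove that every measure on a line has a short description at most scales, because a measure that is uneven at many scales must become concentrated. The proof uses Hellinger affinity, as in Kakutani's dichotomy~\cite{Kak48}. The random shift turns ``most scales'' into a bound on the expected error.

\section{Preliminaries on transport and planar graphs}

We assume that the instance has a solution of finite cost, that edge lengths are positive, and that $\eps<1/2$. Logarithms are binary. Diameters of vertex sets are measured in the whole graph, and $\Ball(v,r)$ is the closed ball.

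\subsection{Transport and dynamic programming}

A \emph{vector} is a finitely supported integer function on the metric space, and $\one_p$ is the indicator of a point $p$. A \emph{link} is an ordered pair $(p,p')$ of points, of length $\dist(p,p')$. Let $\|b\|$ be the least total length of a multiset of links with $b=\sum(\one_p-\one_{p'})$, and let $\|b\|=\infty$ if the entries of $b$ do not sum to zero. This quantity is symmetric and subadditive, and it is computed by a minimum-cost flow. On a line, if the entries sum to zero, then $\|b\|=\int|\sum_{p<y}b(p)|\,dy$.

A \emph{blueprint} is a rooted tree with at most four children per node, together with the following data. The terminals are distributed among the leaves so that those in one leaf share a point. Every node $x$ has a list $\mathcal B_x$ of vectors, and the list of the root is $\{0\}$. A \emph{labeling} $b$ assigns a vector $b_x$ to every node, with $0$ at the root. It is \emph{admissible} if $b_x\in\mathcal B_x$ for all $x$.

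Fix a solution and a color $i$. For a leaf $x$ with terminals at $p$, let $s^i_x=a\one_p$, where $a$ is the number of clients of color $i$ in $x$ minus the total load of color $i$ on the facilities in $x$. For an empty leaf let $s_x^i=0$. Define
\[\price_i(b)=\sum_{x\text{ leaf}}\|b_x-s^i_x\|+\sum_{x\text{ internal}}\Bigl\|b_x-\sum_{y\text{ child of }x}b_y\Bigr\|.\]

\begin{lemma}\label{lem:dp}
Given a blueprint of total size $M$, one can compute in time $(nM)^{\Oh(\ell)}$, for every budget $k$, a solution of cost at most
\[\min\Bigl(\open(\varphi)+\sum_{i=1}^\ell\price_i(b^i)\Bigr),\]
provided this is finite. The minimum ranges over solutions $\varphi$ with budget $k$ and admissible labelings $b^1,\dots,b^\ell$.
\end{lemma}
\begin{proof}
The expression depends on $\varphi$ only through the loads. We minimize it over all admissible labelings and all choices of loads of which at most $k$ are nonzero. The table at a node $x$ is indexed by $(b^1_x,\dots,b^\ell_x)$ and the number of nonzero loads below $x$. At an internal node we try all combinations of entries of the children. At a leaf we process the facilities one by one, keeping track of the total load and the number of nonzero loads.

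By subadditivity, $\|\sum_xs^i_x\|\leq\price_i(b^i)$. So if the price is finite, the clients of color $i$ can be assigned to the facilities with exactly the chosen loads at cost at most $\price_i(b^i)$. A minimum-cost flow finds this assignment.
\end{proof}

\subparagraph*{Bounding the diameter.}
We guess the largest distance $\Lambda$ between a client and its facility in an optimum solution. Then $\Lambda$ is at most the optimum cost. In a graph, delete the edges longer than $\Lambda$. In the plane, join terminals at distance at most $\Lambda$. In both cases the optimum assigns every client within its connected component, and every component has diameter at most $n\Lambda$. We solve each component for all budgets and combine the results by a knapsack dynamic program. If $\Lambda=0$, the components are single points and one-node blueprints solve them exactly.

It therefore suffices to treat an instance of diameter at most $n\Lambda$, with $\Lambda>0$, and to guarantee the following. For every fixed solution $\varphi$, the solution computed for the same budget has expected cost at most
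\begin{equation}\label{eq:goal}
\open(\varphi)+(1+\Oh(\eps))\conn(\varphi)+\Oh(\eps\Lambda/n).
\end{equation}
The theorems then follow by rescaling $\eps$ and, in the randomized case, applying Markov's inequality to the excess over the optimum and to the running time.

\subsection{Tools for planar graphs}

We use two known results.

\begin{lemma}[\cite{KPR93,FT03}]\label{lem:kpr}
Given a planar graph and $\Delta>0$, one can sample in polynomial time a partition of its vertices into sets of diameter at most $\Delta$ that separates any two vertices $u,v$ with probability $\Oh(\dist(u,v)/\Delta)$.
\end{lemma}

\begin{lemma}[Multiplicative weights, see~\cite{AHK12}]\label{lem:mw}
Suppose every object of some family has a loss in $[0,W]$ on each of $N$ indices. Suppose also that an oracle, given a probability distribution on the indices, returns an object whose average loss is at most $a$. Then $\poly(W,\log N)$ oracle calls produce a list of objects whose mean loss on every index is at most $a+1$.
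\end{lemma}

We also need two topological facts. In both, $G$ is a simple plane triangulation.

\begin{lemma}\label{lem:rim}
If $U$ is a connected vertex set and $Y$ is a component of $G-U$, then the set $\Gamma(Y)\subseteq U$ of neighbors of $Y$ is connected.
\end{lemma}
\begin{proof}
Both $Y$ and its complement are connected, so the edges between them form a cycle in the dual graph. Consecutive edges of this cycle lie on a common triangle. Hence their endpoints outside $Y$ are equal or adjacent.
\end{proof}

The next lemma is a version of the fundamental cycle lemma of~\cite{LT79} in which the paths to the root may cross. A vertex set $S$ is \emph{balanced} if every component of $G-S$ has weight at most $w(V)/2$.

\begin{lemma}\label{lem:three}
Let $o$ be a vertex, and for every vertex $v$ let $K(v)$ be a connected set containing $v$ and $o$. Then there is a face $v_1v_2v_3$ such that $K(v_1)\cup K(v_2)\cup K(v_3)$ is balanced.
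\end{lemma}
\begin{proof}
Suppose not. We add sets of edges, and sets of faces, modulo $2$. Fix a $v$--$o$ path $P_v$ in each $K(v)$. For an edge $e=uv$, the edge set $P_u+e+P_v$ has even degrees, so it is the boundary of exactly two sets of faces, which are complementary. The graph $G-(K(u)\cup K(v))$ has a unique component of weight above $w(V)/2$. All faces incident with this component belong to the same one of the two sets. Let $I_e$ be the other set.

Consider a face $\phi$ with edges $e_1,e_2,e_3$. The set $I_{e_1}+I_{e_2}+I_{e_3}$ has the same boundary as $\phi$, so it is $\{\phi\}$ or its complement. Take a vertex $y$ in the component of weight above $w(V)/2$ that remains after deleting the three sets $K(\cdot)$ of $\phi$. A face incident with $y$ differs from $\phi$ and lies in none of the sets $I_{e_j}$. Thus $I_{e_1}+I_{e_2}+I_{e_3}=\{\phi\}$.

Now sum this identity over all faces. On the left every $I_e$ occurs twice, and on the right we obtain all faces. This is a contradiction.
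\end{proof}

\section{Chained cuts in planar graphs}

This section proves Theorem~\ref{thm:cut}. The main work is the following statement about a fixed mass distribution.

\begin{lemma}\label{lem:mass}
Let $G,L,w$ be as in Theorem~\ref{thm:cut}. Let $m_0\colon V\to\mathbb{Q}_{\geq0}$ satisfy $m_0(V)\leq1$ and $m_0(v)\leq L^{-2}$ for all $v$. In expected polynomial time one can find
\begin{itemize}
\item a partition $(A,B)$ of $V$ with $w(A),w(B)\leq\frac34w(V)$;
\item a sequence $(z_i,t_i)_{i\leq q}$ that satisfies~\eqref{eq:chain}, with $q=\Oh(L)$ and $t_i=\Oh(|V|)$;
\item a set $\partial\subseteq V$ meeting every $A$--$B$ path, and for each $v\in\partial$ an index $i(v)$ with $\dist(v,z_{i(v)})\leq t_{i(v)}$,
\end{itemize}
such that $\sum_{v\in\partial}m_0(v)\,t_{i(v)}=\Oh(1/L)$.
\end{lemma}

We first check that the lemma implies Theorem~\ref{thm:cut}. Fix a shortest path $\Pi_{xy}$ for every pair of vertices. Given a probability distribution $p$ on pairs, put
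\[m_0(v)=\sum_{xy\colon v\in\Pi_{xy}}\frac{p_{xy}}{\dist(x,y)+L^2}.\]
This function satisfies the assumptions of Lemma~\ref{lem:mass}. For $x,y$ on different sides of the resulting partition, let $i(x,y)=i(v)$ for some $v\in\partial\cap\Pi_{xy}$. We obtain a chained cut with
\[\sum_{xy}p_{xy}\cdot\frac{\toll(x,y)}{\dist(x,y)/L+L}\leq L\sum_{v\in\partial}m_0(v)\,t_{i(v)}=\Oh(1).\]
Apply Lemma~\ref{lem:mw} with the fractions on the left as losses, and output a uniformly random cut from the list. This gives Theorem~\ref{thm:cut}. The rest of the section proves Lemma~\ref{lem:mass}.

\subparagraph*{The local scale.}
Let $\mu=L^{-2}$ and define the \emph{mass} of $v$ as
\[m(v)=m_0(v)+\min\{w(v)/w(V),\mu\}.\]
Then $m(v)\leq2\mu$ and $\mu\leq m(V)\leq2$. Let $\rho(v)$ be the least integer $r\geq1$ with $m(\Ball(v,r))\geq\mu$. Scan the vertices by nondecreasing $\rho$ and greedily select a set $Z$ for which the balls $\Ball(z,\rho(z))$ are disjoint. Then $|Z|\leq2L^2$. The \emph{scale} of $v$ is the positive integer
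\[\sigma(v)=\min_{z\in Z}\bigl(\rho(z)+\dist(z,v)\bigr).\]
The function $\sigma$ is $1$-Lipschitz. By the greedy choice, every $v$ has some $z\in Z$ with $\rho(z)\leq\rho(v)$ and $\dist(z,v)\leq2\rho(v)$. Hence $\sigma(v)\leq3\rho(v)$, and
\begin{equation}\label{eq:light}
m(\Ball(v,r))\leq2\mu\qquad\text{whenever }r<\sigma(v)/3.
\end{equation}
Every $v\notin Z$ has a neighbor of scale $\sigma(v)-1$, which we make its parent. This defines a spanning forest $\mathcal F$ with root set $Z$. The path in $\mathcal F$ from $v$ to its root $z(v)$ is the \emph{spoke} of $v$. Its length is less than $\sigma(v)$.

We call $u$ and $v$ \emph{near} if $\dist(u,v)=\Oh(\min\{\sigma(u),\sigma(v)\})$. In that case $\sigma(u)=\Theta(\sigma(v))$, so the relation is transitive at the price of a larger hidden constant. We compose it only a bounded number of times, so all constants are absolute. A set is \emph{near $q$ vertices} if there are at most $q$ vertices such that each of its elements is near one of them.

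\subparagraph*{Zones and patches.}
\emph{Band $j$} is the set of vertices with $2^j\leq\sigma(v)<2^{j+1}$. A \emph{zone} is a connected component of the subgraph induced by a band. Two zones are adjacent if an edge joins them.

\begin{claim}\label{cl:tree}
The adjacency graph of the zones is a tree.
\end{claim}
\begin{proof}
The graph is connected. Let $X,Y$ be adjacent zones. The ends of an $X$--$Y$ edge have scales $2^j-1$ and $2^j$ for some $j$. A common neighbor of these ends has one of the two scales, so it lies in $X\cup Y$. Hence every face has an even number of $X$--$Y$ edges. The faces generate the cycle space, so the same holds for every closed walk. If $XY$ were on a cycle of zones, some closed walk of $G$ would use exactly one $X$--$Y$ edge.
\end{proof}

\begin{claim}\label{cl:patch}
In expected polynomial time one can partition every zone into connected sets, called \emph{patches}, so that any two vertices of a patch are near. Moreover, the zones can be classified as \emph{seeded} or \emph{unseeded} so that every unseeded zone is a single patch, and the seeded zones contain $\Oh(L^2)$ patches in total.
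\end{claim}
\begin{proof}
If $|Z|=1$, then band $j$ has diameter $\Oh(2^j)$ and we declare all zones unseeded. Assume $|Z|\geq2$.

We first partition the faces into $\Oh(|Z|)$ \emph{regions}. For a region $R$, let $V(R)$ be the set of vertices on its faces. Call such a vertex \emph{interior} if all its incident faces are in $R$. Each region will have at most four spokes, whose roots we call its \emph{anchors}, such that
\begin{enumerate}
\item[(a)] every vertex of $V(R)$ that is not interior lies on one of these spokes, and
\item[(b)] $z(v)$ is an anchor for every $v\in V(R)$.
\end{enumerate}
Extend $\mathcal F$ to a spanning tree by $|Z|-1$ \emph{extra} edges. The duals of the non-tree edges form a tree $T^*$ on the faces, of maximum degree at most $3$. Mark the faces incident with extra edges, and also the nodes of degree $3$ in the smallest subtree of $T^*$ containing them. There are $\Oh(|Z|)$ marked faces. Each is a region, with the spokes of its three vertices. The remaining regions are the components of $T^*$ minus the marked faces.

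At most two edges of $T^*$ leave such a component $R$. So the boundary of $R$, which has even degrees, consists of at most two non-tree edges and a subforest of $\mathcal F$. The leaves of this subforest are ends of those non-tree edges. The spokes of these at most four ends therefore cover the boundary, which gives (a). A tree of $\mathcal F$ that meets $V(R)$ also contains an end of an extra edge, and this end is not an interior vertex of $R$. So the tree contains a non-interior vertex of $V(R)$, which gives (b).

For each band $j$, sample a partition $\mathcal P_j$ from Lemma~\ref{lem:kpr} with $\Delta=2^j$. Call the pair $(R,j)$ \emph{active} if $\mathcal P_j$ separates two anchors of $R$ that are at distance at most $2^{j+3}$. Two anchors at distance $d$ cause this for
\[\sum_{j\colon2^{j+3}\geq d}\Oh(d/2^j)=\Oh(1)\]
values of $j$ in expectation. We resample until there are $\Oh(|Z|)$ active pairs.

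For an active pair $(R,j)$, every spoke of $R$ meets band $j$ in a path or not at all. Call these paths \emph{seeds}, and merge seeds that share a vertex. There are $\Oh(L^2)$ seeds. A seed in band $j$ is connected and lies in one tree of $\mathcal F$, so its diameter is $\Oh(2^j)$.

Let $X$ be a component of band $j$ minus its seeds. We show that $X$ has diameter $\Oh(2^j)$. This is clear if all roots $z(v)$ with $v\in X$ lie in one part of $\mathcal P_j$. Otherwise $X$ contains an edge $uv$ for which $\mathcal P_j$ separates $z(u)$ and $z(v)$. Let $R$ be the region of a face containing $uv$. Since $\dist(z(u),z(v))\leq2^{j+3}$, property (b) shows that $(R,j)$ is active. Hence $X$ avoids the spokes of $R$, and (a) gives $X\subseteq V(R)$. By (b), the connected set $X$ is covered by four balls of radius $2^{j+1}$, so its diameter is $\Oh(2^j)$.

A zone without seeds is unseeded and forms one patch. In any other zone, attach each component $X$ to one adjacent seed. A seed together with the components attached to it forms a patch.
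\end{proof}

\subparagraph*{Cheap paths and levels.}
For $S\subseteq V$ let $\halo(S)=\bigcup_{v\in S}\Ball(v,\sigma(v)/10)$. By~\eqref{eq:light}, the halo of a single vertex has mass at most $2\mu$. Fix a spanning tree of every patch. The following paths are \emph{cheap}:
\begin{itemize}
\item every edge of $G$;
\item one shortest $u$--$v$ path for all $u,v$ with $\dist(u,v)\leq\sigma(u)/10$;
\item every path in the spanning tree of a patch whose halo has mass at most $4\mu$.
\end{itemize}
Any two vertices of a cheap path are near. The halo of a cheap path has mass at most $4\mu$; for the second kind, this is because the halo lies in $\Ball(u,0.21\,\sigma(u))$.

Fix a vertex $o$. Let $\lvl(v)$ be the distance from $o$ to $v$ in the graph in which two vertices are adjacent when they lie on a common cheap path. The levels of $v$ and of any neighbor of $v$, or of any vertex in $\halo(\{v\})$, differ by at most $1$. Each set $U_i=\{v\colon\lvl(v)\leq i\}$ is connected in $G$.

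A patch is \emph{wide} if two of its vertices have levels that differ by at least $3$, and \emph{narrow} otherwise. Let $n_i$ be the number of narrow patches of seeded zones that meet level $i$, and put
\[c_i=n_i+\mu^{-1}\,m(\{v\colon|\lvl(v)-i|\leq2\}).\]
A narrow patch meets at most three levels, so Claim~\ref{cl:patch} gives
\begin{equation}\label{eq:levels}
\textstyle\sum_ic_i=\Oh(L^2).
\end{equation}

\begin{claim}\label{cl:level}
Let $\Gamma$ be a connected set of vertices of level $i$. Then $m(\halo(\Gamma))\leq c_i\mu$, and $\Gamma$ is near $c_i+1$ vertices.
\end{claim}
\begin{proof}
The first statement holds because the halo lies in levels $i-1$, $i$, and $i+1$.

Let $v\in\Gamma$ lie in a wide patch. Some vertex $u$ of this patch has $|\lvl(u)-i|\geq2$, so the tree path from $v$ to $u$ is not cheap. Take its longest prefix whose halo $H_v$ has mass at most $4\mu$. One more vertex adds at most $2\mu$ to the mass, so $m(H_v)>2\mu$. The prefix is cheap. Hence the vertices of $H_v$ are near $v$ and have levels between $i-2$ and $i+2$.

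Choose a maximal set of such vertices $v$ with pairwise disjoint sets $H_v$. It has at most $c_i-n_i$ elements, and every vertex of $\Gamma$ in a wide patch is near one of them. Choose also one vertex from each of the $n_i$ narrow patches counted above. It remains to treat the vertices of $\Gamma$ in \emph{plain} zones, meaning zones that are unseeded and narrow.

Root the tree of Claim~\ref{cl:tree} at the zone of $o$. Let $v\in\Gamma$, and let $X$ be a plain zone that meets $\Gamma$ and is an ancestor of the zone of $v$, or equal to it. We show that $v$ is near every vertex of $X$. We may assume $i>0$. Take a sequence of $i$ cheap paths leading from $o$ to $v$. Their union meets $X$, say in a vertex $y$ on the $j$-th path. Then $j\geq\lvl(y)\geq i-2$, because $X$ is narrow and meets level $i$. So $y$ lies on one of the last three paths and is near $v$. Since $X$ is a single patch, $y$ is near all of $X$.

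The zones meeting $\Gamma$ form a subtree. Choose one vertex from its topmost zone $X_0$. Now let $v\in\Gamma$ lie in a plain zone. Move up in the subtree for as long as the zones are plain, and let $X$ be the last plain zone reached. If $X=X_0$, then $v$ is near the vertex chosen in $X_0$. Otherwise $\Gamma$ contains an edge between $X$ and its parent, which is not plain. The end of this edge in the parent is near $v$, and it is near one of the vertices chosen earlier.
\end{proof}

\subparagraph*{A connected separator.}

\begin{claim}\label{cl:sep}
One can find a connected balanced set $S$ that is near $\Oh(L)$ vertices and has $m(\halo(S))=\Oh(1/L)$.
\end{claim}
\begin{proof}
Let $i^*$ be the least index for which $U_{i^*}$ is balanced. If $i^*=0$, take $S=\{o\}$. Otherwise, by~\eqref{eq:levels}, choose
\[\max\{0,i^*-L\}\leq a<i^*\leq b<i^*+L\]
such that $c_b=\Oh(L)$, and either $a=0$ or $c_a=\Oh(L)$.

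Let $Y_0$ be the component of $G-U_a$ of weight above $w(V)/2$. The \emph{inner cap} is $V\setminus Y_0$, and its \emph{rim} is $\Gamma(Y_0)$. For each component $Y\subseteq Y_0$ of $G-U_b$, the set $Y\cup\Gamma(Y)$ is an \emph{outer cap} with rim $\Gamma(Y)$. Every cap is connected. A cap minus its rim has weight at most $w(V)/2$ and has no neighbor outside the cap. By Lemma~\ref{lem:rim}, every rim is a connected subset of level $a$ or of level $b$. By Claim~\ref{cl:level}, it is near $\Oh(L)$ vertices and its halo has mass $\Oh(L\mu)$. For $a=0$ the inner rim is $\{o\}$ and the same bounds are immediate.

We define the sets for Lemma~\ref{lem:three}. For $v\notin Y_0$, let $K(v)$ be the inner cap. For $v\in Y_0\cap U_b$, let $K(v)$ be the inner cap together with a sequence of at most $2L$ cheap paths leading from $v$ to $U_a$. For $v\in Y_0\setminus U_b$, let $K(v)$ be the outer cap containing $v$ together with $K(v')$, for one vertex $v'$ of its rim. Note that $v'\in Y_0\cap U_b$.

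By Lemma~\ref{lem:three}, some three of these sets have a balanced union $K$. Let $S$ consist of the at most $6L$ cheap paths used in $K$ and the rims of the at most four caps used in $K$. Every sequence of cheap paths meets the inner rim, and every outer rim used contains the start of a sequence. So $S$ is connected. A component of $G-S$ either avoids $K$ or lies in a cap minus its rim, so $S$ is balanced. The two remaining bounds follow by summing over the paths and rims, since $L\mu=1/L$.
\end{proof}

\subparagraph*{Construction of the cut.}
For $\theta\in[0,1/20]$ let $S_\theta=\{v\colon\dist(v,S)\leq\theta\sigma(v)\}$. As $\sigma$ is $1$-Lipschitz, we have $S\subseteq S_\theta\subseteq\halo(S)$. Let $\partial_\theta$ be the set of vertices of $S_\theta$ that have a neighbor outside $S_\theta$. If $v\in\partial_\theta$, then
\[\dist(v,S)\leq\theta\sigma(v)<\dist(v,S)+2.\]
For uniformly random $\theta$ this has probability at most $40/\sigma(v)$. By trying the polynomially many different sets $S_\theta$, we find one with
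\[\sum_{v\in\partial_\theta}m(v)\sigma(v)\leq40\,m(\halo(S)).\]
Call $v$ \emph{heavy} if $w(v)\geq\mu\,w(V)$. A heavy vertex has $\rho(v)=1$, and so $\sigma(v)\leq3$. Let $\partial$ consist of $\partial_\theta$ and the heavy vertices of $S_\theta$. Then
\begin{equation}\label{eq:boundary}
\sum_{v\in\partial}m(v)\sigma(v)\leq43\,m(\halo(S))=\Oh(1/L).
\end{equation}

Partition $V$ into the following parts: the components of $G-S_\theta$, the heavy vertices of $S_\theta$ as singletons, and the rest of $S_\theta$. The last part has weight at most $m(\halo(S))\,w(V)$, which is at most $w(V)/2$ because $L\geq c$. All other parts also have weight at most $w(V)/2$. Add parts to $A$ until its weight reaches $w(V)/4$, and let $B=V\setminus A$. Both sides have weight at most $\frac34w(V)$. Every edge between different parts has an end in $\partial$.

Finally, assign each vertex of $S$ to a near representative, using $\Oh(L)$ representatives. Join two representatives if they represent adjacent vertices of $S$. Since $S$ is connected, this graph is connected, so it has a walk $z_1,\dots,z_q$ with $q=\Oh(L)$ that visits all representatives. Consecutive vertices of the walk are near, and every $v\in\partial$ is near some $z_{i(v)}$. Put $t_i=c'\sigma(z_i)$ for a sufficiently large integer constant $c'$. Then~\eqref{eq:chain} holds, and $\dist(v,z_{i(v)})\leq t_{i(v)}=\Oh(\sigma(v))$. Together with~\eqref{eq:boundary}, this proves Lemma~\ref{lem:mass} and hence Theorem~\ref{thm:cut}.

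\section{PTAS for \CkM{} in planar graphs}

We now prove Theorem~\ref{thm:planar} by establishing~\eqref{eq:goal} for a connected graph whose edges have length at most $\Lambda$. We may assume $\eps\geq1/n$, since otherwise exhaustive search is fast enough. Let $L=\lceil c\,\eps^{-1}\log n\rceil$.

\subparagraph*{Step 1: Pass to an unweighted triangulation.}
Let $\eta=\eps\Lambda/(n^3L^2)$. Divide all edge lengths by $\eta$ and round them up. Extend the graph to a simple plane triangulation, using new edges whose lengths are polynomially bounded and exceed the diameter. Then subdivide all edges into unit edges.

Each face is now bounded by a cycle. Into a face of length $s$, insert $s$ concentric copies of this cycle. Join consecutive copies by a matching and by diagonals, and join the innermost copy to a new central vertex. This shortens no distance: a path across the face either visits the center and is longer than $s$, or projects to a walk on the boundary that is no longer.

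We obtain a triangulation $G$ of polynomial size with unit edge lengths. Terminals originally at distance $d$ are now at distance between $d/\eta$ and $d/\eta+n$.

\subparagraph*{Step 2: Build the tree.}
Every node holds a set of \emph{items}, each located at a vertex. An item is a terminal or a \emph{portal}. The root holds all terminals. A node is a leaf if its terminals occupy at most one vertex.

At any other node $x$ we sample a chained cut by Theorem~\ref{thm:cut}, with weights specified below. The node gets two children. One receives the items located in $A$, and the other those located in $B$. In addition, for each $i\leq q$, each child receives a new portal $(x,i)$ located at $z_i$.

The \emph{age} of a portal is $0$ in the node where it first appears, and it grows by one in each step down the tree. A portal that is last in its chain has weight $L$. Any other portal has weight $20$ plus its age. Let $w_x(v)$ be the minimum of $L$ and the total weight of the portals of $x$ at $v$, and let $W_x=w_x(V)$. If $x$ has odd depth and $W_x\geq2L$, the cut is sampled for $w=w_x$. Otherwise $w$ is the indicator of the vertices occupied by terminals of $x$. In both cases no vertex has more than half of the weight.

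The number of occupied vertices drops by a factor of at least $4/3$ every two levels, so the depth is $\Oh(\log n)$. There are at most $n$ internal nodes at each depth. Aging multiplies a weight by at most $1.05$, and the new portals of a node weigh $\Oh(L)$. Hence a grandchild $y$ of $x$ satisfies
\[W_y\leq1.05^2\cdot\tfrac34\,W_x+\Oh(L).\]
Since $1.05^2\cdot\frac34<1$, we get
\begin{equation}\label{eq:W}
W_x=\Oh(L)\qquad\text{for every node }x.
\end{equation}

\subparagraph*{Rerouting a solution.}
Before defining the lists, we describe the labelings they must contain. Fix a solution $\varphi$ and a color with $n'\geq1$ clients. We give every node a multiset of at most $n'$ links between its items. The root gets the links $(u,\varphi(u))$ for the clients $u$ of this color.

Consider an internal node $x$. A link with both ends on the same side goes to the corresponding child. Every other link is first assigned to the index that the chained cut provides for its ends. Let $T_x$ be the total toll of these links. Let $\tau_x$ be the least power of two that is at least $\max\{1,T_x/L\}$, and define the units
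\[u_i=\lceil\tau_x/t_i\rceil.\]
We treat the links from $A$ to $B$ and those from $B$ to $A$ separately. For $i=1,\dots,q-1$ in turn, reassign fewer than $u_i$ links from $i$ to $i+1$, so that the number left at $i$ is a multiple of $u_i$. Then split every link at the portal $(x,i)$ to which it is now assigned, and give each half to the child that holds its other end. Each child receives at most one link for every link of $x$.

\begin{claim}\label{cl:round}
Processing $x$ increases the total length of the links by $\Oh(T_x+L)$. For each direction, if $a_iu_i$ links end up at index $i<q$, then $\sum_{i<q}a_i=\Oh(L)$.
\end{claim}
\begin{proof}
The initial assignment adds at most $2T_x$ to the length. By~\eqref{eq:chain}, the reassignment at index $i$ adds at most $2t_i(u_i-1)\leq2\tau_x$ per direction. Since $q\tau_x=\Oh(T_x+L)$, the first statement follows.

Suppose that $\beta_i$ links of the given direction are initially assigned to $i$. At most $\tau_x/t_{i-1}$ more arrive from index $i-1$, and none arrive if $i=1$. As $u_i\geq\tau_x/t_i$ and $t_i\leq c\,t_{i-1}$, we get $a_i\leq\beta_it_i/\tau_x+c$. The sum is at most $T_x/\tau_x+cq=\Oh(L)$.
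\end{proof}

The \emph{value} of a portal in a node is the number of links entering it minus the number leaving it. Splitting a link does not change the degrees of its ends, so a portal keeps its value as it moves down the tree. Let $b_x(v)$ be the total value of the portals of $x$ located at $v$. Then $|b_x(v)|\leq n$.

The two copies of a new portal have opposite values, so $b_x$ is the sum of the labels of the children of $x$. At a leaf $x$, the vector $s_x-b_x$ for our color equals $\sum(\one_p-\one_{p'})$ over the links $(p,p')$ of $x$. Therefore the price of $b$ is at most the total length of the links in the leaves.

\subparagraph*{Step 3: List the labels.}

\begin{claim}
For each node $x$ one can compute, without knowing $\varphi$, a list $\mathcal B_x$ of $2^{\Oh(L)}$ vectors that contains $b_x$.
\end{claim}
\begin{proof}
By~\eqref{eq:W}, only $\Oh(1)$ vertices have $w_x(v)=L$. For these we try all values of $b_x(v)$, which gives $n^{\Oh(1)}$ choices.

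Consider the portals at the other vertices. None of them is last in its chain. If $k_s$ of them have age $s$, then $\sum_s(20+s)k_s=\Oh(L)$ by~\eqref{eq:W}. In particular only $\Oh(\sqrt L)$ different ages occur. All portals of age $s$ come from one ancestor $y$, and there are $\Oh(\log n)$ possibilities for $\tau_y$. Guessing all these numbers gives $L^{\Oh(\sqrt L)}=2^{\Oh(L)}$ choices and determines the units.

By Claim~\ref{cl:round}, the values of the portals of age $s$, divided by their units, form a vector $\alpha\in\mathbb Z^{k_s}$ with $\sum_j|\alpha_j|\leq M$, where $M=\Oh(L)$. For any $\lambda\in(0,1]$, the number of such vectors is at most
\[e^{\lambda M}\Bigl(\sum_{a\in\mathbb Z}e^{-\lambda|a|}\Bigr)^{k_s}\leq e^{\lambda M}(4/\lambda)^{k_s}.\]
Take $\lambda=2^{-s}$ and multiply over all ages. The product is at most $e^{2M}\cdot2^{\sum_s(s+2)k_s}=2^{\Oh(L)}$.
\end{proof}

We apply Lemma~\ref{lem:dp} to the resulting blueprint. This takes time $2^{\Oh(\ell L)}=n^{\Oh(\ell/\eps)}$.

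\subparagraph*{Approximation factor.}
Fix a color as above. Let $Q_j$ be the total length of the links in the nodes of depth $j$ and in the leaves of smaller depth. The links of a node are determined before its cut is sampled. By Theorem~\ref{thm:cut} and Claim~\ref{cl:round},
\[\E[Q_{j+1}]\leq(1+\Oh(1/L))\,\E[Q_j]+\Oh(nn'L).\]
The depth is $\Oh(\log n)=\Oh(\eps L)$, so the expected price for this color is at most $(1+\Oh(\eps))Q_0+\Oh(nn'L^2)$. The values $Q_0$ of all colors sum to at most $\conn(\varphi)/\eta+n^2$. Measured in the original unit of length, the expected total price is thus at most
\[(1+\Oh(\eps))\conn(\varphi)+\Oh(\eta n^2L^2)=(1+\Oh(\eps))\conn(\varphi)+\Oh(\eps\Lambda/n).\]
The labelings are admissible, so Lemma~\ref{lem:dp}, run with distances in this unit, gives~\eqref{eq:goal}. This proves Theorem~\ref{thm:planar}.

\section{EPTAS for \CkM{} in the plane}

Theorem~\ref{thm:plane} rests on a statement about points on a line. All intervals are half-open. The \emph{dyadic} subintervals of depth $j$ arise from cutting an interval into $2^j$ equal parts. We regard a multiset $\nu$ of points as a vector, and write $\nu|_I$ for its restriction to $I$ and $\nu(I)$ for the number of its points in $I$.

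\begin{lemma}\label{lem:line}
Given $\eps$, $n$, and $D$, one can construct for every interval $I$ a list $\mathcal L(I)$ of vectors with the following property. For every interval $I_0$ and every multiset $\nu$ of at most $n$ points in $I_0$,
\[\sum_I\frac1{|I|}\min_{b\in\mathcal L(I)}\bigl\|\nu|_I-b\bigr\|=\Oh(\eps)\cdot\nu(I_0),\]
where $I$ ranges over the dyadic subintervals of $I_0$ of depth less than $D$. The size of a list and the time to construct it are at most $2^{2^{\poly(1/\eps)}}\cdot2^{\Oh(D)}\cdot n^{\Oh(1)}$.
\end{lemma}

The point of the lemma is that the constant in $2^{\Oh(D)}$ does not depend on $\eps$. We first derive the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
We establish~\eqref{eq:goal}. Round the terminals to a grid of spacing $\eps\Lambda/n^2$. This changes the cost of every solution by $\Oh(\eps\Lambda/n)$. After scaling distances and fees, the terminals lie in $\{0,\dots,N-1\}^2$, where $N=\Oh(n^3/\eps)$ is a power of two. Distances may be computed to within a negligible additive error.

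For $\alpha,\beta\in\{0,\dots,N-1\}$, take the square of side $2N$ with lower left corner $(-\alpha-\frac12,\,-\beta-\frac1{2N})$. Its quadtree, down to unit squares, is the tree of our blueprint. Each unit square contains one integer point. No segment between two terminals passes through a corner of a square. Indeed, such a segment meets the vertical grid lines at rational heights with denominator less than $2N$.

Apply Lemma~\ref{lem:line} with $D=\log N+2$ to the sides of the squares. For a non-root square $x$, let $\mathcal B_x$ consist of all vectors $\sum_I(b_I-b'_I)$, where $I$ ranges over the four sides of $x$ and $b_I,b_I'\in\mathcal L(I)$. We run Lemma~\ref{lem:dp} for all $N^2$ shifts and keep the best solution. As $2^{\Oh(D)}=(n/\eps)^{\Oh(1)}$, the running time is as claimed.

Fix a solution $\varphi$ and a color. Draw a directed segment from each client of this color to its facility, and let $Q$ be the total length of the segments. Let $b_x$ be the multiset of points where segments leave the square $x$, minus the multiset of points where they enter it. The label of an internal node is the sum of the labels of its children. In a leaf, the pieces of the segments are links that realize $s_x-b_x$. So the price of $b$ is at most $Q$.

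On each side of each non-root square, replace the multisets of exits and of entries by their best approximations from the list of that side. This gives an admissible labeling $\tilde b$. Every label occurs in two terms of the price, so the price of $\tilde b$ is at most $Q+2\sum_x\|b_x-\tilde b_x\|$.

We bound the last sum for a uniformly random shift. Fix $\beta$, a vertical line with half-integer abscissa, and a direction of crossing. Let $\nu$ be the multiset of the corresponding crossing points. The sides that can appear on this line are the dyadic subintervals of the vertical extent $I_0$ of the root. An interval $I$ with $1\leq|I|\leq N$ is a side with probability at most $1/|I|$ over $\alpha$, and then it is a side of at most two squares. By Lemma~\ref{lem:line}, the expected error on this line is $\Oh(\eps)\,\nu(I_0)$.

The numbers $\nu(I_0)$, taken over all vertical lines and both directions, sum to at most $Q$. Horizontal lines are treated in the same way. Summing over the colors, the expected total price is at most $(1+\Oh(\eps))\conn(\varphi)$. Some shift achieves this bound, which gives~\eqref{eq:goal}.
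\end{proof}

It remains to prove Lemma~\ref{lem:line}. Let $g$ be the least power of two with $g\geq1/\eps$, and let $R=g^2$. Let $K$ be the least power of two with $K\geq\max\{D/g,\,2^{R^{10}}\}$, and let $L=KR$. Then
\begin{equation}\label{eq:param}
L\geq gD\qquad\text{and}\qquad Kg\leq2D+2^{\poly(1/\eps)}.
\end{equation}

\subparagraph*{Two codes.}
Consider an interval $I$ with $m=\nu(I)>0$ and identify it with $[0,1)$. Let $\Phi(y)=\nu([0,y))/m$. We will approximate $\Phi$ by a step function $\tilde\Phi$ taken from a fixed family of $2^{\Oh(Kg)}$ functions.

Given $\tilde\Phi$ and $m$, let $b$ be the vector on the closure of $I$ whose entries sum to $m$ and whose prefix sums on each step equal the integer nearest to $m\tilde\Phi$. Since $m\Phi$ is integer-valued, this rounding at most doubles the error. Hence
\begin{equation}\label{eq:cdf}
\frac1{|I|}\bigl\|\nu|_I-b\bigr\|\leq2\,\nu(I)\int_0^1|\Phi-\tilde\Phi|.
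\end{equation}
The list $\mathcal L(I)$ consists of these vectors, for all $\tilde\Phi$ in the family and all $m\in\{0,\dots,n\}$. By~\eqref{eq:param} it has the required size. The family comes from two codes.

The \emph{crude code} cuts $I$ into $M=Kg=L/g$ equal parts and records $\lfloor M\Phi\rfloor$ at their left ends. On each part, $\tilde\Phi$ is the recorded value divided by $M$. The records are nondecreasing, so there are at most $4^M$ of them. The error is $\int|\Phi-\tilde\Phi|\leq2/M=2g/L$.

The \emph{fine code} cuts $I$ into $K$ equal \emph{blocks} and each block into $R$ equal \emph{cells}. A block is \emph{rough} if, at an end of one of its cells, $\Phi$ differs by more than $1/L$ from its linear interpolation between the ends of the block. We call $I$ \emph{good} if it has at most $2K/R$ rough blocks, and \emph{bad} otherwise.

For a good interval, record the set of rough blocks. Record also $\lfloor L\Phi\rfloor$ at the ends of all blocks and at the ends of all cells of rough blocks. These are at most $3K+1$ nondecreasing integers between $0$ and $L$, so the number of records is at most
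\[2^K\binom{L+3K+1}{3K+1}=2^{\Oh(K\log R)}\leq2^{\Oh(Kg)}.\]
By linear interpolation in the other blocks, the record determines $\Phi$ at every cell end up to an error of $2/L$. On each cell let $\tilde\Phi$ be the estimate at its left end. Since $\Phi$ is monotone, $\int|\Phi-\tilde\Phi|\leq3/L$.

\subparagraph*{Bad intervals are rare.}

\begin{claim}\label{cl:bad}
The bad dyadic intervals of depth less than $D$ satisfy $\sum_I\nu(I)=\Oh(D/R+R^9)\cdot\nu(I_0)$.
\end{claim}
\begin{proof}
Pick a uniformly random point of $\nu$. Let $I_j$ be the dyadic interval of depth $j$ containing it, and let $d_j=\nu(I_j)/|I_j|$ be its density. Put $r=\log R$ and $\kappa=\log K$. Then $I_{j+\kappa}$ is the block of $I_j$ that contains the point.

Call depth $j$ \emph{uneven} if the distribution of $\nu|_{I_j}$ among the $R$ equal parts of $I_j$ has total variation distance at least $R^{-2}$ from uniform. Call $j<D$ \emph{critical} if
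\[j+\kappa\text{ is uneven}\qquad\text{and}\qquad d_{j+\kappa}\leq R\,d_j.\]

Let $I$ be a bad interval of depth $j$. Fewer than $K/R$ of its blocks $J$ have $\nu(J)>R^2\nu(I)/L$. So at least $K/R$ of its blocks are rough and satisfy $\nu(J)\leq R^2\nu(I)/L$. If the point falls into such a block, then $j$ is critical. Indeed, the deviation from linearity exceeds $\nu(I)/L\geq R^{-2}\nu(J)$, and the ratio of the densities is at most $KR^2/L=R$. Every rough block has $\nu(J)>\nu(I)/L$, so these blocks contain at least $\nu(I)/R^2$ points. Therefore
\begin{equation}\label{eq:critical}
\sum_{I\text{ bad}}\nu(I)\leq R^2\,\nu(I_0)\cdot\E[\text{number of critical depths}].
\end{equation}

Cut $I_j$ into $2^h$ equal parts, and let $p_1,\dots,p_{2^h}$ be the fractions of $\nu(I_j)$ that they contain. Then
\[\E\Bigl[\sqrt{d_j/d_{j+h}}\;\Big|\;I_j\Bigr]=\sum_i\sqrt{p_i\,2^{-h}}\leq\sqrt{1-\delta^2},\]
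where $\delta$ is the total variation distance of $(p_i)$ from uniform. The inequality is the standard bound on Hellinger affinity, which follows from Cauchy--Schwarz. So the conditional expectation is always at most $1$. If $h=r$ and $j$ is uneven, it is at most $e^{-\gamma}$ with $\gamma=R^{-4}/2$.

Let $N_j$ be the number of uneven depths among $j+\kappa-r,\ j+\kappa-2r,\ \dots$ that are at least $j$. Conditioning successively at these depths gives
\[\E\Bigl[\sqrt{d_j/d_{j+\kappa}}\cdot e^{\gamma N_j}\Bigr]\leq1.\]
Put $T=R^6$. By Markov's inequality,
\[\Pr[j\text{ is critical and }N_j\geq T]\leq\sqrt R\,e^{-\gamma T}=\sqrt R\,e^{-R^2/2}=\Oh(R^{-3}).\]

We count the critical depths with $N_j<T$ deterministically. Among any $\kappa$ consecutive depths, each residue class modulo $r$ contains at most $T$ of them. Indeed, if $j_0<\dots<j_T$ were such depths, then the uneven depths $j_0+\kappa,\dots,j_{T-1}+\kappa$ would all be counted in $N_{j_T}$. Their total number is therefore at most
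\[rT(D/\kappa+1)\leq D/R^3+R^7,\]
where we used $r\leq R$ and $\kappa\geq R^{10}$. The expected number of critical depths is thus $\Oh(D/R^3+R^7)$, and~\eqref{eq:critical} gives the claim.
\end{proof}

Use the fine code on good intervals and the crude code on bad ones. Intervals with $\nu(I)=0$ contribute no error. By~\eqref{eq:cdf} and Claim~\ref{cl:bad}, the sum in Lemma~\ref{lem:line} is at most
\[\nu(I_0)\cdot\Oh\Bigl(\frac DL+\frac gL\Bigl(\frac DR+R^9\Bigr)\Bigr).\]
Since $L\geq gD$ and $L\geq2^{R^{10}}$, this is $\Oh(\eps)\cdot\nu(I_0)$. This proves Lemma~\ref{lem:line} and completes the proof of Theorem~\ref{thm:plane}.

\end{document}
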